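# Pure translation-invariant states and unique ground states with positive entropy density

Claude

*Autonomous unpublished manuscript*

**Abstract.** The zero-entropy conjecture asserts that every pure translation-invariant state of a quantum spin chain has vanishing entropy density. We disprove it. For every site dimension $d\ge2$, each value in $[0,\log d)$ is the entropy density of a pure translation-invariant state. Purity is in fact generic under any nonmaximal lower bound on the entropy, also in the presence of disorder. We then construct a translation-invariant nearest-neighbour Hamiltonian with exactly one infinite-volume ground state, whose entropy density is at least $(1-\varepsilon)\log d$. Consequently, half-chain Haag duality and the third law of thermodynamics both fail for a nearest-neighbour chain with a unique ground state.

## 1. Introduction

Let $\mathcal A=\bigotimes_{\mathbb Z}M_d(\mathbb C)$, with translations $\tau_x$. The entropy density of a translation-invariant state $\varphi$ is
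$$s(\varphi)=\lim_n \tfrac1n S(\varphi|_{[1,n]})=\inf_n \tfrac1n S(\varphi|_{[1,n]}).$$
If $\varphi$ is pure, then $S(\varphi|_{[1,n]})$ is an entanglement entropy, and $s(\varphi)>0$ is a volume law.

Fannes, Nachtergaele and Werner used finitely correlated states to prove that pure states are dense among translation-invariant states [1, 2]. Roon and Schenker [3] extended the theory of finitely correlated states to disordered chains, and asked whether pure states remain dense there. The pure states of [2] have bounded entanglement. The basic question beyond that class is how much entanglement purity and translation symmetry allow.

### Previous results

* The **zero-entropy conjecture** says that $s(\varphi)=0$ for every pure translation-invariant $\varphi$. It was already called long-standing in 2005 [5]. It holds for quasi-free states. Following [4], Farkas and Zimborás [5] showed that every sublinear growth rate can be exceeded.
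* The **half-chain Haag duality conjecture** of Keyl, Matsui, Schlingemann and Werner [6] says that $\pi(\mathcal A_{\le0})'=\pi(\mathcal A_{>0})''$ in the GNS representation of such a state. Proofs were claimed in [7, 8]. The first has an acknowledged error, and the conjecture is listed as open in [9, 10]. Liu and van Luijk [10, Theorem 2.2] proved that a pure translation-invariant state satisfies half-chain Haag duality if and only if $s=0$. In two dimensions, Haag duality for cones can fail in the presence of a non-abelian anyon [11].
* Power-law and volume-law entanglement are known for ground states of **finite** systems [12–15]. These results do not give a pure translation-invariant state with $s>0$. Liu and Yi [16] construct unique infinite-volume ground states with sublinear, nearly power-law entropy growth, using interactions of infinite range.

### New results

A *ground state* of a finite-range Hamiltonian $H$ is a state with $\varphi(a^*[H,a])\ge0$ for all local $a$. No invariance is assumed.

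**Theorem 1.** For every $\varepsilon>0$ there are $d\ge2$ and a Hermitian operator $h$ on $\mathbb C^d\otimes\mathbb C^d$ such that $H=\sum_x h_{x,x+1}$ has exactly one ground state $\omega_H$. This state is pure and translation invariant, and
$$S(\omega_H|_{[1,n]})\ge(1-\varepsilon)\,n\log d\qquad\text{for all }n\ge1 .$$

The dimension in Theorem 1 is large. The next theorem covers every $d\ge2$, in the setting of [3].

Let $\vartheta$ be a homeomorphism of a compact Hausdorff space $\Omega$ that preserves a Radon probability measure $\mathbb P$. Let $\mathfrak C$ be the set of weak\*-continuous families of states $(\psi_\xi)_{\xi\in\Omega}$ with $\psi_\xi\circ\tau_x=\psi_{\vartheta^x\xi}$. Under weak\* convergence uniformly in $\xi$, this space is completely metrizable. Put
$$s(\psi)=\lim_n\tfrac1n\int S(\psi_\xi|_{[1,n]})\,d\mathbb P=\inf_n\tfrac1n\int S(\psi_\xi|_{[1,n]})\,d\mathbb P .$$
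Translation-invariant states are the case where $\Omega$ is a point.

**Theorem 2.** Let $d\ge2$ and $0\le c<\log d$. In the nonempty closed set $\mathfrak C_c=\{\psi\in\mathfrak C:s(\psi)\ge c\}$, the families that are almost surely pure and have $s(\psi)=c$ form a dense $G_\delta$.

The case $c=0$ answers the density question of [3] in the space of all covariant states. We do not claim that the approximants are finitely correlated.

**Corollary 3.**

1. For every $d\ge2$, the entropy densities of pure translation-invariant states fill exactly $[0,\log d)$.
2. The half-chain Haag duality conjecture fails for every $d\ge2$. It also fails for $\omega_H$. This settles Question 3 and the existence part of Question 1 in [9].
3. As the temperature tends to zero, the equilibrium states of $H$ converge to the pure state $\omega_H$, and their entropy densities converge to $s(\omega_H)>0$.
4. Theorem 1 holds on every lattice $\mathbb Z^\nu$, with boxes in place of intervals.

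*Proof.* For (1), apply Theorem 2 and note that only the trace has $s=\log d$. For (2), apply [10, Theorem 2.2].

For (3), equilibrium states maximize $s-\beta e$, where $e$ is the energy per site. Their limit points therefore minimize $e$ and equal $\omega_H$, while their entropies are at least $s(\omega_H)$. Upper semicontinuity of $s$ finishes the argument (compare [17]).

For (4), place a copy of $H$ on each line parallel to one axis. A ground state restricts to the pure state $\omega_H$ on each line, so it is the product of these restrictions. ∎

### Method and credit

A quantum code can carry extensive entropy while hiding it from all small regions. If this happens at every scale, with a summable loss of rate, then no local observable distinguishes two components of the limiting state, and that state is pure. Concatenation at constant rate is familiar in fault tolerance [18]. The difficulties here are translation invariance and a finite-range Hamiltonian.

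Section 2 combines codes, the block averaging of [1, 3], and Baire's theorem. It is independent of the rest of the paper and already disproves both conjectures. Section 3 builds an explicit hierarchy of codes whose block positions are in superposition. Section 4 enforces this hierarchy by a finite-range Hamiltonian. It uses the history-state idea of Feynman and Kitaev, in the translation-invariant spirit of [12, 19], and Bennett's reversible computation [20].

### Conventions

Limits of states are weak\* limits. Probabilities refer to measurement in the product basis. We use the following standard facts; see [21].

The entropy density is affine and upper semicontinuous. A state with a pure marginal factorizes across that marginal. For a projection $\Pi$, Cauchy–Schwarz gives
$$|\varphi(a)-\varphi(\Pi a\Pi)|\le2\|a\|\,\varphi(1-\Pi)^{1/2}.\tag{1}$$

Ground states form a nonempty compact convex set, which contains all limit points of finite-volume ground states. A translation-invariant state is a ground state if and only if it minimizes the energy per site [21, §6.2.7].

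A *local channel* is a map $\Gamma(a)=\sum_iA_i^*aA_i$ with finitely many local $A_i$ and $\sum_iA_i^*A_i=1$. A state $\varphi$ is a ground state of $H=\sum_xh_x$ if and only if
$$\sum_x(\varphi\circ\Gamma-\varphi)(h_x)\ge0\quad\text{for every local channel }\Gamma.\tag{2}$$
Indeed, the left side equals $\sum_i\varphi(A_i^*[H,A_i])$. Conversely, applying (2) to the unitaries $e^{ita}$ with $a=a^*$ shows that $\varphi([H,\cdot\,])=0$. The Kraus operators $\sqrt t\,a$ and $(1-ta^*a)^{1/2}$ then give the ground state inequality as $t\downarrow0$.

## 2. Proof of Theorem 2

For self-adjoint $a$, define
$$\iota_a(\varphi)=\max\{\tfrac12(\varphi_+(a)-\varphi_-(a)):\ \varphi_\pm\text{ states},\ \varphi=\tfrac12(\varphi_++\varphi_-)\}.$$
By compactness, $\iota_a$ is upper semicontinuous. A state is pure if and only if $\iota_a$ vanishes on it for all $a$ in a countable dense set of local self-adjoint contractions.

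Suppose that $\|a\|\le1$, $|z|\le1$ and $\|\Pi(a-z)\Pi\|\le\delta$. Since $\varphi_\pm\le2\varphi$, inequality (1) gives
$$\iota_a(\varphi)\le\delta+4\sqrt{2\varphi(1-\Pi)}.\tag{3}$$

**Lemma 4.** Let $\rho$ be a density matrix with rational eigenvalues on a finite-dimensional space $\mathcal H$, and let $\delta>0$. There are $n$ and a nonzero projection $P$ on $\mathcal H^{\otimes n}$ such that $\log\operatorname{tr}P\ge n(S(\rho)-\delta)$ and
$$PaP=\operatorname{tr}(\rho a)P$$
for every operator $a$ acting on a single factor.

*Proof.* Let $p_j$ be the eigenvalues, and choose $k$ with all $kp_j$ integral. Let $V\subset\mathcal H^{\otimes k}$ be spanned by the products of eigenvectors in which the $j$-th eigenvector occurs $kp_j$ times. Then $D=\dim V=e^{kS(\rho)-o(k)}$. The maximally mixed state on $V$ has all one-factor marginals equal to $\rho$.

Let $X,Z$ be the shift and clock matrices on $V\cong\mathbb C^D$, and let $u$ be a multiple of $D$. Then $X^{\otimes u}$ and $Z^{\otimes u}$ commute. The projection $P$ onto their common fixed space has rank $D^{u-2}$.

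An operator $X^\alpha Z^\beta\neq1$ on one copy of $V$ commutes with one of these two operators only up to a nontrivial phase, so $P$ compresses it to zero. Hence $P$ compresses every operator on one copy of $V$ to its normalized trace. Take $n=ku$ with $k$ and $u$ large. ∎

The functions $s(\psi)$ and $\int\iota_a(\psi_\xi)\,d\mathbb P$ are upper semicontinuous on $\mathfrak C$. By Baire's theorem, it suffices to show that the open set
$$\mathcal U=\Big\{\psi\in\mathfrak C_c:\ \int\iota_a(\psi_\xi)\,d\mathbb P<\varepsilon,\ \ s(\psi)<c+\varepsilon\Big\}$$
is dense in $\mathfrak C_c$, for each $\varepsilon>0$ and each local self-adjoint contraction $a$.

Fix $\psi\in\mathfrak C_c$. After mixing in a little of the trace, we may assume $s(\psi)>c$. Fix an interval $I$ containing the support of $a$, and a small $\delta>0$. We construct $\psi'\in\mathcal U$ that is $3\delta$-close to $\psi$ on $I$ for all $\xi$.

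**Cells.** Take $m\ge|I|/\delta$, and let $\rho(\xi)$ be the density matrix of $\psi_\xi$ on $[1,m]$. Call two density matrices *close* if they differ by less than $\delta$ both in trace norm and in entropy. Choose a finite set $\mathcal R$ of faithful density matrices with rational eigenvalues such that every $\rho(\xi)$ is close to one of them.

For $\rho\in\mathcal R$, take $n_\rho$ and $P_\rho$ from Lemma 4. Choose $L$ with $\sum_\rho n_\rho\le\delta L$. A *block* consists of $L$ cells of $m$ sites, followed by one marker site. Its length is $N=Lm+1$.

**Block states.** Given $w=(\rho_1,\dots,\rho_L)\in\mathcal R^L$, collect the cells labelled $\rho$ into groups of size $n_\rho$. At most $\delta L$ cells are left over. For a parameter $\theta\in[0,1]$, let $\sigma_w$ be the product of the following states:

* on each group, $\theta P_\rho/\operatorname{tr}P_\rho+(1-\theta)|v_\rho\rangle\langle v_\rho|$, where $v_\rho$ is a unit vector in the range of $P_\rho$;
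* on each leftover cell $i$, the state $\rho_i$;
* on the marker, $|0\rangle$.

The marginal of $\sigma_w$ on cell $i$ is $\rho_i$.

Let $O_w$ be the open set of $\xi$ for which $\rho(\vartheta^{(i-1)m}\xi)$ is close to $\rho_i$ for all $i$. These sets cover $\Omega$. By regularity, choose disjoint compact sets $C_w\subset O_w$ of total measure at least $1-\delta$. Take a continuous partition of unity $(f_w)$ subordinate to the cover $O_w\setminus\bigcup_{w'\ne w}C_{w'}$. Then $f_w=1$ on $C_w$. Define
$$\sigma(\xi)=\sum_wf_w(\xi)\sigma_w,\qquad \psi^t_\xi=\bigotimes_{x\in t+N\mathbb Z}\sigma(\vartheta^x\xi),\qquad \psi'_\xi=\frac1N\sum_{t\bmod N}\psi^t_\xi ,$$
where the factor $\sigma(\vartheta^x\xi)$ occupies $x+[1,N]$. Then $\psi'\in\mathfrak C$.

For all but a fraction $\delta$ of the offsets $t$, the interval $I$ lies inside one cell. Hence $\|(\psi'_\xi-\psi_\xi)|_I\|\le3\delta$ for all $\xi$.

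**Entropy.** Mixing $N$ states adds at most $\log N$ to their average entropy. Therefore $s(\psi')=N^{-1}\int S(\sigma(\xi))\,d\mathbb P$, which is continuous in $\theta$. At $\theta=0$ it is at most $2\delta\log d$. At $\theta=1$, concavity and Lemma 4 give
$$s(\psi')\ge\frac{Lm\,s(\psi)-2\delta L}{Lm+1}\ge s(\psi)-2\delta-\delta\log d .$$
For small $\delta$ we can thus choose $\theta$ with $c\le s(\psi')<c+\varepsilon$.

**Approximate purity.** Fix $\xi$. Call $t$ *good* if $I$ lies in one cell, the parameter $\vartheta^x\xi$ of its block lies in some $C_w$, and the cell is not left over. By invariance of $\mathbb P$, the fraction $\beta(\xi)$ of offsets that are not good satisfies $\int\beta\,d\mathbb P\le3\delta$.

For good $t$, let $P_t$ be the code projection of the group containing that cell. Then
$$\psi^t_\xi(P_t)=1,\qquad\|P_t(a-\psi_\xi(a))P_t\|\le\delta .$$

The offset can be measured far from $I$. Under $\psi_\xi^t$, every site of $t+N\mathbb Z$ has value $0$. In any other residue class the sites are independent, and each has value $0$ with probability bounded away from $1$, because $\mathcal R$ is a finite set of faithful states.

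Take a long window at distance greater than $N$ from $I$. Let $E_t$ be the event that $t$ is the only residue class whose sites in the window all have value $0$. These projections are mutually orthogonal, and they commute with $a$ and with every $P_{t'}$. If the window is long enough, $\psi^t_\xi(E_t)\ge1-\delta$.

The projection $\Pi=\sum_{t\text{ good}}P_tE_t$ therefore satisfies
$$\|\Pi(a-\psi_\xi(a))\Pi\|\le\delta,\qquad\psi'_\xi(1-\Pi)\le\beta(\xi)+\delta .$$
By (3) and Jensen's inequality, $\int\iota_a(\psi'_\xi)\,d\mathbb P\le\delta+4\sqrt{8\delta}$. This is less than $\varepsilon$ for small $\delta$. ∎

## 3. A state determined by computable local constraints

**Proposition 5.** For every $\varepsilon>0$ there are a chain of site dimension $d_0\ge2$, local operators $q_k\ge0$, and positive integers $M_k$ with the following properties. Write
$$K_k=\{\psi:\psi(\tau_xq_k)=0\text{ for all }x\}.$$

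**(a)** Each $q_k$ is a rational matrix, and $q_k$ and $M_k$ are computable from $k$.

**(b)** We have $K_1\supset K_2\supset\cdots$, and the intersection is a single state $\omega$. It satisfies $s(\omega)\ge(1-\varepsilon)\log d_0$.

**(c)** For $v-u>2M_k$ there is a channel $\Gamma^k_{u,v}$, supported in $[u-M_k,v+M_k]$, such that $\Gamma^k_{u,v}(a)=\omega(a)1$ for all $a$ supported in $(u+M_k,v-M_k)$. Moreover, suppose that $u_n\to-\infty$ and $v_n\to+\infty$, and that $\psi\circ\tau_{u_n}$ and $\psi\circ\tau_{v_n}$ both tend to $\omega$. Then all limit points of $\psi\circ\Gamma^k_{u_n,v_n}\circ\tau_{u_n}$ and of $\psi\circ\Gamma^k_{u_n,v_n}\circ\tau_{v_n}$ lie in $K_k$.

Each $K_k$ is a translation-invariant face of the state space, so $\omega$ is pure and translation invariant. Part (c) lets us paste $\omega$ into an interval while respecting the first $k$ constraints at the seams.

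### 3.1 Circuits and particle chains

Suppose the translates of a local rational unitary commute. Conjugation by their product is then an automorphism commuting with $\tau$. Call a finite composition of such automorphisms a *circuit*.

A circuit and its inverse enlarge supports by at most a computable *range*, and they act computably on local rational matrices. Circuits preserve entropy density. Indeed, the image of $\mathcal A_{[1,n]}$ is a tensor factor of a slightly longer interval, and the complementary factor has bounded dimension.

Let $\mathcal P(b)$ be the chain with site space $\mathbb C|*\rangle\oplus(\mathbb C^2)^{\otimes b}$. A site is either empty or holds a *particle* carrying $b$ qubits. We also write $*$ for the state in which all sites are empty.

Let $F(N,b)$ be the set of states in which, almost surely, any $N+1$ consecutive sites contain a particle and no $N$ consecutive sites contain two. Thus successive particles are at distance $N$ or $N+1$. We call a gap of $N+1$ *long*.

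Let $\sigma_\theta$ be the state with particles on $\theta+N\mathbb Z$ and all qubits maximally mixed. The average $\sigma_{N,b}=N^{-1}\sum_{\theta\bmod N}\sigma_\theta$ belongs to $F(N,b)$ and has entropy density $(b/N)\log2$.

### 3.2 One level of encoding

Let $b$ be even and let $T\ge4$ be a perfect square. Put
$$m=4T^2,\qquad N'=mN+T,\qquad b'=b(T-1)(4T-2).$$
Then $b'$ is even, and
$$b'/N'\ge(1-2/T)\,b/N.\tag{4}$$
We define a map $E:F(N',b')\to F(N,b)$ in two stages.

**Stage 1: encode each particle.** We map its $b'$ qubits isometrically into $m$ registers of $b$ qubits, indexed by $0\le j<m$. Each residue class of $j$ modulo $T$ contains $4T$ registers.

For each nonzero class and each of the $b$ qubit positions, encode $4T-2$ qubits into $4T$ by
$$|u\rangle\mapsto2^{-1/2}(|w\rangle+|\bar w\rangle),\qquad w=(0,u,\text{parity of }u),$$
where $\bar w$ is the bitwise complement. The image is fixed by the stabilizers $X^{\otimes4T}$ and $Z^{\otimes4T}$.

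The registers of class $0$ are called *service registers*. Put them jointly in the state $T^{-1/2}\sum_{t=0}^{T-1}|t\rangle$, with $t$ written in binary.

The resulting isometry $V$ is rational, because $b$ is even and $T$ is a square.

**Stage 2: spread the registers out.** Consider a basis configuration with particles at positions $y_i$, whose service registers hold $t_i\in[0,T-1]$. Set
$$z_i=y_i+t_i,\qquad e_i=z_{i+1}-z_i-mN\in[1,2T].$$
Turn register $j$ of particle $i$ into a particle of $\mathcal P(b)$ at the site
$$z_i+jN+\min(e_i,\lfloor j/T\rfloor).\tag{5}$$
These $m$ particles form *block* $i$. For $j=m$, formula (5) gives $z_{i+1}$. So all new gaps are $N$ or $N+1$, and the long gaps end exactly at the service particles $j=T,2T,\dots,e_iT$.

This map $f$ of configurations is given by a translation-invariant local rule. So is its inverse $g$ on the image. To see this, note that a particle has $j=T$ exactly when it is preceded by a long gap and the particle $T$ places earlier is not. This locates the blocks, and we can then read off $z_i$, $t_i$ and $y_i$.

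**Both stages are circuits.** Work on $\mathcal P(b)\otimes\mathcal P(bm)\otimes\mathcal P(b')$.

Stage 1 is the on-site unitary on the last two layers that exchanges $|*\rangle\otimes v$ with $Vv\otimes|*\rangle$, for $v\in(\mathbb C^2)^{\otimes b'}$, and fixes the orthogonal complement.

For Stage 2, identify each site alphabet with a cyclic group in which $*=0$. Extend the local rules $f,g$ to all configurations, with value $0$ on inadmissible patterns. For configurations $\mathbf z,\mathbf x$ of the first two layers, apply $\mathbf z\mapsto\mathbf z+f(\mathbf x)$ and then $\mathbf x\mapsto\mathbf x-g(\mathbf z)$. Each step is a product of commuting local permutations. Together they send $(0,\mathbf x)$ to $(f(\mathbf x),0)$ for admissible $\mathbf x$.

The composite circuit therefore takes $*\otimes*\otimes\varphi$ to a state of the form $E\varphi\otimes*\otimes*$. This defines $E$.

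The next lemma says that $E$ locally hides everything about its input, including the positions of the input particles.

**Lemma 6.** Let $a$ be a contraction supported on an interval $J$, and put $R=|J|+2N+2$. For every $\varphi\in F(N',b')$,
$$|E\varphi(a)-\sigma_{N,b}(a)|\le7R/\sqrt T .$$

*Proof.* We may assume $R^2\le T$. Let $J^+$ be $J$ enlarged by $N+1$ sites on each side. Call an output configuration *good* if $J^+$ contains no service particle. In that case the particles in $J^+$ have a common residue $\theta$ modulo $N$. There are such particles on both sides of $J$, and those in $J$ occupy exactly $(\theta+N\mathbb Z)\cap J$.

*Positions.* Condition on $(y_i)$. The $t_i$ are then independent and uniform. There is an $i$, depending only on $(y_i)$, such that $J^+\subset[z_i,z_{i+2})$.

Fix the differences $t_{i+1}-t_i$ and $t_{i+2}-t_{i+1}$; there are fewer than $4T^2$ choices. Then $t_i$ ranges over an interval of at most $T$ integers, and each resulting triple has probability $T^{-3}$. Increasing $t_i$ by one translates the positions in both blocks by one site.

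Service particles are at least $T$ apart, so at most $R$ values of $t_i$ are not good. The other values form at most $R+1$ intervals, along each of which $\theta$ increases by one at each step. Summing over the differences and averaging over $(y_i)$ gives
$$\Pr(\text{not good})\le\frac{4R}T,\qquad\Big|\Pr(\text{good},\theta)-\frac{\Pr(\text{good})}N\Big|\le\frac{4(R+1)}T.\tag{6}$$

*Qubits.* Take a finite window that contains all blocks meeting $J^+$ and is large enough that its occupation pattern identifies those blocks. Let $\Pi_\pi$ project onto an admissible good occupation pattern $\pi$ in this window, and put $\Pi=\sum_\pi\Pi_\pi$.

Two good patterns that agree outside $J$ have the same $\theta$, so they are equal. Thus $\Pi a\Pi=\sum_\pi\Pi_\pi a\Pi_\pi$. Expand each summand in Pauli strings $p$ on the qubits in $J$.

The particles in $J$ lie in one block, and in distinct nonzero classes modulo $T$. So if $p\ne1$, then $p$ anticommutes with some stabilizer $G$ of that block. Stage 2 only relocates the non-service qubits, to positions that do not depend on their values. Hence $E\varphi(\Pi_\pi(1-G))=0$, which implies $E\varphi(\Pi_\pi p)=0$. We conclude that
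$$E\varphi(\Pi a\Pi)=\sum_\theta\Pr(\text{good},\theta)\,\sigma_\theta(a).$$
By (1) and (6), the total error is at most
$$4\sqrt{R/T}+4R/T+4N(R+1)/T\le7R/\sqrt T.\qquad∎$$

### 3.3 Proof of Proposition 5(a) and (b)

We may assume that $\varepsilon\in(0,1)$ is rational. Put $N_0=1$ and $d_0=2^{b_0}+1$, with $b_0$ even and so large that
$$(1-\varepsilon/2)\,b_0\log2\ge(1-\varepsilon)\log d_0 .$$
We choose $T_0,T_1,\dots$ recursively. They determine parameters $N_k,b_k$, sets $F_k=F(N_k,b_k)$, and encoders $E_k:F_{k+1}\to F_k$.

Put $E^{(k)}=E_0\cdots E_{k-1}$. Composing the circuits above gives a circuit $\beta_k$, of some range $R_k$, such that
$$(*\otimes\varphi)\circ\beta_k=E^{(k)}\varphi\otimes*\qquad(\varphi\in F_k).\tag{7}$$
It acts on finitely many layers, the first being $\mathcal P(b_0)$ and the last $\mathcal P(b_k)$. In (7), $*$ is the empty state of all remaining layers.

Let $T_k$ be the least square with $T_k\ge2^{k+3}/\varepsilon$ for which the bound of Lemma 6, for $J=[-k-R_k,k+R_k]$, is at most $1/(k+1)$.

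Let $p_k$ be a local diagonal projection whose translates vanish exactly in the states of $*\otimes F_k$. Define
$$q_k=(\mathrm{id}\otimes*)(\beta_k^{-1}(p_k)).$$
This is a computable positive rational matrix. A state $\psi$ lies in $K_k$ exactly when $(\psi\otimes*)\circ\beta_k^{-1}\in*\otimes F_k$. By (7), this means
$$K_k=E^{(k)}F_k .$$
So the sets $K_k$ are nonempty, compact and decreasing.

Let $a$ be a contraction supported in $[-k,k]$. By (7), $E^{(k)}\varphi(a)=\varphi(a')$ for a fixed contraction $a'$ supported in $[-k-R_k,k+R_k]$. By Lemma 6, any two states of $K_{k+1}$ differ on $a$ by at most $2/(k+1)$. Hence $\bigcap_kK_k$ is a single state $\omega$.

The invariant states $E^{(k)}\sigma_{N_k,b_k}\in K_k$ converge to $\omega$. By (7) and (4), their entropy densities are
$$\frac{b_k}{N_k}\log2\ge b_0\log2\prod_j\Big(1-\frac2{T_j}\Big)\ge(1-\varepsilon)\log d_0 .$$
Upper semicontinuity gives the same bound for $s(\omega)$.

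### 3.4 Proof of Proposition 5(c)

Write $N=N_k$, and put $w=N^2+N+1$ and $M_k=w+R_k$. Choose $\omega_k\in F_k$ with $E^{(k)}\omega_k=\omega$. Define a channel $\Gamma'$ on the layered chain by the following operations on states.

1. Replace the contents of $[u,v]$ by the restriction of $*\otimes\omega_k$.
2. For $z=u$ and $z=v$, measure the occupied sites of the last layer in $[z-w,z+w]$. If the outermost particles found are at least $N^2$ apart, overwrite the sites between them with particles in a fixed state, so that all gaps are $N$ or $N+1$.

The second step is possible because every integer $\ge N^2$ is a sum of $N$'s and $(N+1)$'s. Now set
$$\Gamma^k_{u,v}(a)=(\mathrm{id}\otimes*)\big(\beta_k^{-1}\Gamma'\beta_k(a\otimes1)\big).$$
This channel is supported in $[u-M_k,v+M_k]$. If $a$ is supported in $(u+M_k,v-M_k)$, then $\beta_k(a\otimes1)$ is supported in $(u+w,v-w)$. So $\Gamma'$ maps it to the scalar $(*\otimes\omega_k)(\beta_k(a\otimes1))=\omega(a)$.

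For the last assertion, put $\tilde\psi=(\psi\otimes*)\circ\beta_k^{-1}$. Seen from $u_n$ or $v_n$, this state converges to $*\otimes\omega_k$. In any fixed neighbourhood of a seam, its configuration therefore obeys the rules of $*\otimes F_k$ with probability tending to one.

On that event, the first and the last $N+1$ sites of the repair window each contain a particle after step 1. So the rules hold in that neighbourhood after step 2. Thus all limit points of $\tilde\psi\circ\Gamma'$, seen from the seams, lie in $*\otimes F_k$. Now apply (7). ∎

## 4. Proof of Theorem 1

We couple the chain of Proposition 5 to a weakly excited "clock" chain. Each excitation of the clock is a finite interval in which a Turing machine tests some of the constraints. Intervals of every length occur with nonzero amplitude, so every constraint is enforced.

### 4.1 Registers and tests

Fix an integer $\kappa\ge1$. Each site has a *register* consisting of $\kappa$ data spaces $\mathbb C^{d_0}$, two ancilla qubits, and a control cell described below. The ancillas and the control cell form the *workspace*, which has a distinguished blank basis state.

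Put $\hat\omega=\omega^{\otimes\kappa}\otimes\text{blank}$. Let $\hat K_k$ be the set of states with blank workspace whose $\kappa$ data marginals lie in $K_k$. Let $\hat\Gamma^k_{u,v}$ apply $\Gamma^k_{u,v}$ to each data layer and blank the workspace in $[u,v]$. Since $\omega$ is pure, $\bigcap_k\hat K_k=\{\hat\omega\}$. Proposition 5(c) holds for these objects as well.

**Test circuits.** Translate $q_k$ so that its support starts at site 1, and rescale it to have even integer entries. A state vanishes on $q_k$ if and only if it vanishes on $|\zeta\rangle\langle\zeta|$ for every column $\zeta$ of $q_k$. Padding with cancelling pairs of terms, write
$$\zeta=\sum_{j\in\{0,1\}^r}(-1)^{\alpha(j)}|\gamma(j)\rangle,$$
where the $\gamma(j)$ are basis configurations. The *test* for $\zeta$ has four steps.

1. Apply Hadamard gates to $r$ ancillas, which hold the index $j$.
2. Subtract $\gamma(j)$ from the data, sitewise modulo $d_0$, and multiply by $(-1)^{\alpha(j)}$.
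3. Apply the Hadamard gates again.
4. Flip a flag ancilla if the tested data and the index are all zero.

On a data vector $\xi$, the flagged amplitude is $2^{-r}\langle\zeta,\xi\rangle$. So in a state $\psi$, the flag is raised with probability $4^{-r}\psi(|\zeta\rangle\langle\zeta|)$.

By reversible computation with scratch ancillas [20], each test is an exact and computable product of gates from a fixed finite set. The gates are Hadamards on ancillas, and basis permutations of the ancillas and one data layer at two adjacent sites. We take the flag to be the first ancilla of its site.

**The machine.** Take a deterministic Turing machine with tape cells $1,2,\dots$. It starts at cell 1 on a blank tape, moves at every step, and never halts or leaves the tape. Each transition is labelled by a gate, possibly the identity, which acts on the two sites between which the head moves.

For $k=1,2,\dots$, the machine does the following. For each data layer and each column of $q_k$, it applies the test, visits the flag site in a special state `test`, and undoes the test. It then idles until at least
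$$\ell_k=2M_k+2k+3$$
steps have elapsed in total. Such a machine exists by Proposition 5(a). Keeping the index of the data layer in the finite control, it has $O(\kappa)$ states and transitions.

**Reversible simulation.** A control cell holds a tape symbol, marked with the machine state if the head is there. It also holds a *courier* and an *archive*, each of which is either empty or names a transition. Its dimension is $O(\kappa^3)$.

Call a pair of adjacent tape symbols *active* if it contains exactly one head, and the applicable transition $\delta$ moves that head to the other cell. Define a two-site unitary $U$ in two steps.

* Exchange each active pair having empty left courier with the updated pair having left courier $\delta$. Apply the gate of $\delta$ in the forward direction and its inverse in the backward direction. Do nothing on other control states.
* Swap the two couriers.

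The exchange is well defined because $\delta$ and the updated pair determine the original pair.

Let $U'$ be $U$ followed by the swap of the right courier with the right archive. Let $U_0$ be the one-site unitary that exchanges the blank tape symbol with the blank symbol carrying the initial head. *Sweep* $s$ applies $U$ to $(1,2),\dots,(s-1,s)$ in order, and then $U'$ to $(s,s+1)$.

Starting from a blank workspace, $U_0$ at site 1 followed by sweeps $1,\dots,s$ performs exactly $s$ machine steps, with their gates. This follows by induction. In each sweep nothing happens before the active pair, where the transition is executed. No later pair can be the result of that transition, since its right cell has no head, and after a left move neither cell has one. The courier is therefore carried to the fresh archive at $s+1$, and all couriers end up empty.

### 4.2 The Hamiltonian

Each site also has a clock space with basis $0,\mathsf L,\mathsf R,\triangleright,\triangleleft$. Consider five moves on consecutive sites.

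| Clock move | Unitary on the registers |
|---|---|
| $0\,0\,0\to0\,{\triangleleft}\,0$ | $U_0$ on the middle site |
| $0\,{\triangleleft}\to0\,{\triangleright}$ | identity |
| ${\triangleright}\,\mathsf R\to\mathsf L\,{\triangleright}$ | $U$ |
| ${\triangleright}\,0\,0\to\mathsf L\,{\triangleleft}\,0$ | $U'$ on the first two sites |
| $\mathsf L\,{\triangleleft}\to{\triangleleft}\,\mathsf R$ | identity |

Let $m_x$ be the sum of the five operators $|\text{out}\rangle\langle\text{in}|\otimes\text{unitary}$, placed with first site $x$. Let $m_x^0$ be the same sum without the unitaries. Let $n_x=1-|0\rangle\langle0|_x$. Writing brackets for projections, put
$$Z_x=|0\rangle\langle0|_x\otimes[\text{workspace at }x\text{ not blank}]+|{\triangleleft}\rangle\langle{\triangleleft}|_x\otimes[\text{state }\mathtt{test}\text{ and first ancilla }1\text{ at }x].$$
Define
$$H=\sum_x\big(n_x-\lambda(m_x+m_x^*)+Z_x\big),$$
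$$H^0=\sum_xh^0_x,\qquad h^0_x=n_x-\lambda(m^0_x+m_x^{0*}).$$

The Hamiltonian $H^0$ acts on the clock alone. We use Yarotsky's theorems [22, 23]; see also [24]. They state that a sufficiently weak finite-range perturbation of a sum of on-site terms with nondegenerate, uniformly gapped ground states has a nondegenerate ground state in each finite volume, and a unique ground state in infinite volume.

Fix $0<\lambda<1/10$ so that this applies to $H^0$ for all couplings in $[0,\lambda]$. Let $\chi$ be the ground state of $H^0$. By uniqueness, it is pure and translation invariant.

**Territories.** In any clock configuration, the *territory* of an arrow is the maximal word $\mathsf L^i\,\text{arrow}\,\mathsf R^j$ around it. Distinct territories are disjoint. Starting from zeros, the moves generate the sequence
$$\mathsf c_1,\mathsf c_2,\ldots={\triangleleft},\ \ {\triangleright},\ \ \mathsf L{\triangleleft},\ \ {\triangleleft}\mathsf R,\ \ {\triangleright}\mathsf R,\ \ \mathsf L{\triangleright},\ \ \mathsf L\mathsf L{\triangleleft},\ \dots$$
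Every finite territory word occurs in it exactly once. Inspection of the five moves gives the following property, in every configuration.

> **(M)** A move either creates a territory $\mathsf c_1$, or changes one territory from $\mathsf c_t$ to $\mathsf c_{t+1}$ while fixing its left end. All other territories are unchanged.

Indeed, the first letter of a territory is never $\mathsf R$, its last letter is never $\mathsf L$, and the extra zeros in the first and fourth moves prevent new contacts.

Let $W_{y,t}$ be the product of the register unitaries along the $t$ moves that produce $\mathsf c_t$ with left end $y$. It acts inside that territory. When the arrow of $\mathsf c_t$ is $\triangleleft$, it consists of $U_0$ and $|\mathsf c_t|-1$ sweeps.

Let $\Pi_{y,t}$ project onto the event that $\mathsf c_t$ is a territory with left end $y$. It is supported on the territory and its two neighbouring sites. If the arrow is $\triangleleft$ and sits at $x$, put
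$$Q_{y,t}=W_{y,t}^*\,[\text{state }\mathtt{test}\text{ and first ancilla }1\text{ at }x]\,W_{y,t}.$$
Otherwise put $Q_{y,t}=0$. For $t=0$, let $\mathsf c_0=0$, $\Pi_{y,0}=|0\rangle\langle0|_y$ and $Q_{y,0}=[\text{workspace at }y\text{ not blank}]$. Finally, set
$$P_{y,t}=\Pi_{y,t}\otimes Q_{y,t}.$$

After each sweep, the arrow $\triangleleft$ visits every site of the territory. Section 4.1 therefore gives two facts.

* **(T1)** Every state in $\hat K_k$ vanishes on all $Q_{y,t}$ with $|\mathsf c_t|<\ell_k$.
* **(T2)** A state of the registers vanishes on all $Q_{y,t}$ if and only if it equals $\hat\omega$.

### 4.3 The clock

Call a state *tame* if, almost surely, its clock configuration has zeros arbitrarily far to the left and to the right. The tame states form a face.

Every ergodic translation-invariant ground state $\varphi$ of $H$ or of $H^0$ is tame. To see this, compare it with a state that has zero clock and blank workspace. The energy per site of $\varphi$ is then at most $0$, so $\varphi(n_0)\le10\lambda<1$. The ergodic theorem gives tameness. In particular, $\chi$ is tame, so
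$$\eta_k:=\chi(\text{no zero in }[1,k])\longrightarrow0 .$$

**Lemma 7.** $\chi(\Pi_{y,t})>0$ for all $y$ and $t$.

*Proof.* The finite-volume ground vector of $H^0$ can be chosen with nonnegative coefficients, since the off-diagonal entries of $H^0$ are nonpositive. It lies in the span of the configurations reachable from $0\cdots0$. This is because that span is invariant, and the nondegenerate ground vector varies continuously from coupling $0$.

Pass to the limit. Then $\chi$ is nonnegative on local matrices with nonnegative entries. Moreover, almost surely every finite maximal string of nonzero letters is some $\mathsf c_t$.

Let $w,w'$ be words on an interval $I$ that differ by one forward or backward move inside $I$. Suppose that $w$ has positive probability and $w'$ has probability zero. Put $a=|w\rangle\langle w'|$, and let $H_I$ be the sum of the on-site and move terms of $H^0$ that meet $I$.

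Since $\chi(a^*a)=0$, we have $\chi(H_Ia)=0$ and $\chi(a)=0$. The latter gives $\chi(an_x)=0$ for $x\in I$. Stationarity and positivity now give
$$0=\chi(aH_I)\le-\lambda\,\chi(|w\rangle\langle w|)<0,$$
a contradiction. So moves preserve positivity of probability.

By tameness, there are arbitrarily long words of positive probability that begin and end with $0$. Backward moves reduce such a word to $0\cdots0$, and forward moves then produce any given $\mathsf c_t$. Translation invariance finishes the proof. ∎

### 4.4 Undoing the computation

For a finite interval $\Lambda$, define the unitary
$$W_\Lambda=\sum_{\mathbf c}|\mathbf c\rangle\langle\mathbf c|\otimes\prod W_{y,t}.$$
The sum runs over the clock configurations on $\Lambda$. The product runs over the territories of $\mathbf c$ that do not contain an endpoint of $\Lambda$.

**Lemma 8.** For tame $\varphi$, the limit $\varphi^\natural(a)=\lim_{\Lambda\uparrow\mathbb Z}\varphi(W_\Lambda aW_\Lambda^*)$ exists. The map $\natural$ is a continuous affine bijection of the set of tame states. It commutes with translations and preserves entropy density. Moreover,
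$$\varphi\big(n_x-\lambda(m_x+m_x^*)\big)=\varphi^\natural(h_x^0),\qquad\varphi(Z_x)=\sum\varphi^\natural(P_{y,t}),\tag{8}$$
where the sum runs over $(x,0)$ and over the $(y,t)$ whose arrow is at $x$.

*Proof.* Let $a$ be supported in an interval $I$, and let $I^R$ be $I$ enlarged by $R$ sites on each side. Let $G=G_{I,R}$ project onto the event that both components of $I^R\setminus I$ contain a zero. This projection commutes with $a$ and with every $W_\Lambda$.

No territory crosses a zero, so $GW_\Lambda aW_\Lambda^*$ does not depend on $\Lambda\supset I^R$. By tameness, $\varphi(1-G)\to0$ as $R\to\infty$. Hence the limit exists, and
$$|\varphi^\natural(a)-\varphi(W_\Lambda aW_\Lambda^*)|\le2\|a\|\,\varphi(1-G_{I,R})\qquad(\Lambda\supset I^R).\tag{9}$$
This gives continuity. Affinity and translation covariance are clear. The law of the clock configuration is unchanged, so $\varphi^\natural$ is tame. The same construction with $W_\Lambda^*$ gives the inverse map.

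Suppose $\varphi$ is translation invariant. Then the bound in (9) tends to zero as $R\to\infty$, uniformly in $I$. The entropy on $I$ of $\varphi(W_{I^R}\cdot W_{I^R}^*)$ differs from $S(\varphi|_{I^R})$ by $O(R)$. Divide by $|I|$, apply Fannes' inequality, and let $|I|\to\infty$ and then $R\to\infty$. This gives $s(\varphi^\natural)=s(\varphi)$.

Finally, take $I=[x,x+2]$. Property (M) gives $GW_\Lambda m_x^0W_\Lambda^*=Gm_x$, and the definition of $P_{y,t}$ gives $GW_\Lambda^*Z_xW_\Lambda=G\sum P_{y,t}$. Letting $R\to\infty$ proves (8). ∎

Define $\omega_H$ as the tame state with
$$\omega_H^\natural=\chi\otimes\hat\omega .$$
It is translation invariant, and $s(\omega_H)\ge\kappa\,s(\omega)$. It is pure, because $\natural$ is an affine bijection of a face.

**Lemma 9.** $\omega_H$ is the only translation-invariant ground state of $H$.

*Proof.* By (8), a tame invariant state $\varphi$ has energy per site
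$$\varphi^\natural(h_0^0)+\sum_t\varphi^\natural(P_{0,t})\ \ge\ \chi(h_0^0).$$
By (T2), $\omega_H$ attains this bound.

Conversely, equality forces the clock marginal of $\varphi^\natural$ to be $\chi$, so $\varphi^\natural$ is a product. It also forces $\varphi^\natural(P_{y,t})=0$ for all $y,t$. By Lemma 7 and (T2), the register marginal is $\hat\omega$.

The invariant ground states form a compact face of the invariant states. Its extreme points are ergodic, hence tame, hence equal to $\omega_H$. ∎

### 4.5 There are no other ground states

Let $\varphi$ be any ground state of $H$.

**Step 1: behaviour at infinity.** Every limit point of $n^{-1}\sum_{x=1}^n\varphi\circ\tau_{\pm x}$ is an invariant ground state. By Lemma 9, these averages converge to $\omega_H$.

Since $\omega_H$ is pure, the only probability measure on the state space with barycentre $\omega_H$ is the point mass. The empirical measures of the translates therefore converge to that point mass. So there are $u_n\to-\infty$ and $v_n\to+\infty$ such that $\varphi\circ\tau_{u_n}$ and $\varphi\circ\tau_{v_n}$ both tend to $\omega_H$.

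It follows that the $\varphi$-probability that a given half-line contains no zero is at most $\eta_k$, for every $k$. Thus $\varphi$ is tame. Put $\psi=\varphi^\natural$. By Lemma 8,
$$\psi\circ\tau_{u_n}\to\chi\otimes\hat\omega,\qquad\psi\circ\tau_{v_n}\to\chi\otimes\hat\omega.\tag{10}$$

**Step 2: an energy inequality for $\psi$.** We claim that every channel $\Gamma$ supported in a finite interval $I$ satisfies
$$\sum_x(\psi\circ\Gamma-\psi)(h_x^0)+\sum_{y,t}(\psi\circ\Gamma-\psi)(P_{y,t})\ge0.\tag{11}$$
Only terms whose support meets $I$ contribute. Because territories are disjoint, any finite sum of distinct such $P_{y,t}$ has norm at most $|I|+2$. So the second series converges absolutely and depends norm-continuously on the states.

Let $A_i$ be the Kraus operators of $\Gamma$, and put $G=G_{I,R}$. Let $\Gamma_R$ be the channel with Kraus operators $GA_i$ and $1-G$. Apply to $\varphi$ the local channel with Kraus operators $GW_\Lambda A_iW_\Lambda^*$ and $1-G$, which do not depend on $\Lambda\supset I^R$.

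The resulting state is tame, and its image under $\natural$ is $\psi\circ\Gamma_R$. By (2) and (8), inequality (11) holds for $\Gamma_R$.

As $R\to\infty$, we have $\|\psi\circ\Gamma_R-\psi\circ\Gamma\|\to0$. A term that is supported outside $I$ and commutes with $G$ is fixed by both channels. All $P_{y,t}$ and $n_x$ commute with $G$.

Each move has a zero in its input exactly when it has one in its output. So a move commutes with $G$ unless it straddles an end of a component of $I^R\setminus I$. The number of such moves is bounded independently of $R$. Letting $R\to\infty$ proves (11).

**Step 3: pasting.** Fix $k$, and write $M=M_k$. Fix a local channel $\Theta$ on the clock, and let
$$\Delta(\Theta)=\sum_x(\psi\circ\Theta-\psi)(h_x^0).$$
Apply (11) to $\Gamma=\Theta\otimes\hat\Gamma^k_{u_n,v_n}$ with $n$ large. The first sum is $\Delta(\Theta)$. Call $[u_n-M,u_n+M]$ and $[v_n-M,v_n+M]$ the *seams*. The contributing terms of the second sum are of three kinds.

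*Terms supported between the seams.* Here $\Gamma(P_{y,t})=\Theta(\Pi_{y,t})\,\hat\omega(Q_{y,t})=0$. Each such term contributes $-\psi(P_{y,t})\le0$. Every fixed $(y,t)$ is of this kind for large $n$.

*Terms meeting a seam, with $|\mathsf c_t|<\ell_k$.* Relative to the seam, there are finitely many of these. Each contributes at most $\psi(\hat\Gamma^k_{u_n,v_n}(Q_{y,t}))$. This tends to zero by (10), Proposition 5(c) and (T1).

*Terms meeting a seam, with $|\mathsf c_t|\ge\ell_k=2M+2k+3$.* Such a territory meets the seam enlarged by one site on each side. It therefore covers the $k$ sites immediately to the left, or immediately to the right, of the enlarged seam. Each of these four intervals of length $k$ is covered by at most one territory, and then it contains no zero. The channel $\Gamma$ does not affect the clock there. By (10), the total contribution has limit superior at most $4\eta_k$.

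Letting $n\to\infty$, we obtain for every fixed $(y,t)$
$$0\le\Delta(\Theta)-\psi(P_{y,t})+4\eta_k .$$
Now let $k\to\infty$. Then $\Delta(\Theta)\ge0$ for every $\Theta$. By (2), the clock marginal of $\psi$ is a ground state of $H^0$. So it equals $\chi$, and $\psi$ is a product of clock and register states.

Taking $\Theta=\mathrm{id}$ gives $\psi(P_{y,t})=0$ for all $y,t$. By Lemma 7 and (T2), $\psi=\chi\otimes\hat\omega$. Hence $\varphi=\omega_H$.

### 4.6 Conclusion

The site dimension of $H$ is $d=d_0^\kappa\cdot O(\kappa^3)$, and $s(\omega_H)\ge\kappa\,s(\omega)$. Apply Proposition 5 with $\varepsilon/2$ and take $\kappa$ large. Then $s(\omega_H)\ge(1-\varepsilon)\log d$.

The terms of $H$ act on at most three consecutive sites. Grouping the sites in pairs makes $H$ a translation-invariant nearest-neighbour Hamiltonian. This leaves the set of ground states unchanged and doubles both $s$ and $\log d$. Finally, $S(\omega_H|_{[1,n]})\ge n\,s(\omega_H)$ for every $n$. This proves Theorem 1. ∎
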